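\documentclass[oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lx}{\lessapprox}
\newcommand{\dif}{\,\mathrm{d}}

\title{Theta functions, squares of wave packets, and the sup-norm problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $L^2$-normalized Hecke--Maass form of eigenvalue $\lambda$ on the compact arithmetic surface attached to a maximal quaternion order is $O(\lambda^{1/5+\eps})$. This improves the exponent $5/24$ of Iwaniec and Sarnak, and no amplifier is used. We cut the form into wave packets and represent their squares by a theta kernel that factors into a unary and a ternary theta series. The problem then becomes a first moment of central $L$-values weighted by point values of eigenforms. We bound this moment in short spectral windows by finding cancellation in exponential sums over the order.
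\end{abstract}
\maketitle

\section{Introduction}

A Laplace eigenfunction $\phi$ of eigenvalue $\lambda$ on a compact surface satisfies $\|\phi\|_\infty\ll\lambda^{1/4}\|\phi\|_2$. On a hyperbolic surface, the exponent $1/4$ is expected to be replaceable by any positive number. For Hecke--Maass forms on arithmetic surfaces, Iwaniec and Sarnak \cite{IS} proved in 1995 that
\begin{equation}\label{eq:IS}
\|\phi\|_\infty\ll\lambda^{\frac5{24}+\eps}\|\phi\|_2 .
\end{equation}
Their method of amplification has since been carried over to number fields and to groups of higher rank, see for instance \cite{BHMM,BM,Ma}. In the original problem, \eqref{eq:IS} is still the bound used in the recent literature \cite{HH,HK}. Iwaniec and Sarnak noted that a lower bound for short sums of squares of Hecke eigenvalues would give the exponent $3/16$. Such lower bounds are available for almost all forms \cite{Ju} and for Eisenstein series \cite{Yo}, but not for a given cusp form.

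A second approach to sup-norms goes through the theta correspondence. It was introduced by Steiner \cite{St} on the $3$-sphere. Khayutin and Steiner \cite{KS} used it to prove a sharp pointwise fourth moment bound for holomorphic forms of large weight, and Khayutin, Nelson, and Steiner \cite{KNS} treated the level aspect. For fourth moments of Maass forms, see \cite{AH}. The argument of \cite{KS} depends on the fast decay of the Bergman kernel. The spectral projector for Maass forms oscillates and decays slowly, and the analogous matrix count only returns the exponent $1/4$. In this paper, we use the theta correspondence in a different way and go below \eqref{eq:IS}.

\begin{thm}\label{thm:main}
Let $\Gamma<\mathbf{SL}_2(\RR)$ be the group of norm one elements of a maximal order in an indefinite quaternion division algebra over $\mathbb{Q}$. Let $\phi$ be a Hecke--Maass form on $\Gamma\backslash\HH$ with Laplace eigenvalue $\lambda$. Then, for every $\eps>0$,
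\[
\|\phi\|_\infty\ll_{\Gamma,\eps}\lambda^{\frac15+\eps}\|\phi\|_2 .
\]
\end{thm}

With $\lambda=\frac14+T^2$, this replaces $T^{5/12}$ by $T^{2/5}$. The result is unconditional and covers two fifths of the distance from \eqref{eq:IS} to the conditional bound $T^{3/8}$. The analytic core of the proof is a moment estimate, whose simplest case is the following.

\begin{thm}\label{thm:mixed}
Let $\sigma$ run through an orthonormal basis of Hecke--Maass forms on $\Gamma\backslash\HH$, with eigenvalues $\frac14+t_\sigma^2$. Then, uniformly in $z\in\HH$ and $T\ge2$,
\[
\sum_{|t_\sigma-T|\le T^{1/5}}L(\tfrac12,\sigma)\,|\sigma(z)|^2\ll_{\Gamma,\eps}T^{\frac65+\eps}.
\]
\end{thm}

This is the bound that the Lindel\"of Hypothesis and the local Weyl law would give. Estimating the geometric side of the pre-trace formula trivially proves it only for windows of length $T^{1/3}$.

Several ingredients come from earlier work. The factorization of the quaternary theta kernel on the diagonal, followed by the Rallis inner product formula, is the basis of Nelson's work on quantum variance \cite{N1,N2}. It is related to Selberg's observation that the square of an eigenform is the Shimura lift of its product with a unary theta series \cite{Ci}. In terms of $L$-functions, our use of it amounts to a sharp bound for the first moment of $L(\frac12,\operatorname{Ad}\phi\times\sigma)$ near $t_\sigma=2T$. Moments of this kind were studied for the $L^4$-norm problem by Blomer, Khan, and Young \cite{BKY} and by Humphries and Khan \cite{HK}. Our wave packets are localized vectors in the spirit of \cite{NV}. Finally, Blomer \cite{Bl} bounded sup-norms of Eisenstein series by exponential sum estimates that are uniform in a lattice. The contributions of this paper are the reduction of the sup-norm of a cusp form to a moment as in Theorem \ref{thm:mixed}, and the bound for that moment.

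We restrict ourselves to maximal orders in division algebras and do not track the dependence on $\Gamma$. Surfaces with cusps would require an analysis of the continuous spectrum, which is not attempted here.

Section \ref{sec:method} outlines the argument. Section \ref{sec:packets} introduces wave packets, and Section \ref{sec:theta} bounds their squares by a moment of $L$-values. In Section \ref{sec:geometric}, this moment is converted into exponential sums, which are estimated in Section \ref{sec:sums}. Both theorems are deduced in Section \ref{sec:proof}.

\section{General Method}\label{sec:method}

This section is a sketch and is not used in the proofs. We ignore factors of $T^\eps$. Let $1\le\Delta\le T$ and $M=(T/\Delta)^{1/2}$. Divide the directions at a point $z$ into $M$ arcs $\theta$, and let $\phi_\theta$ be the $L^2$-normalized part of $\phi$ that travels in the directions of $\theta$. Then $\phi(z)\approx M^{-1/2}\sum_\theta\phi_\theta(z)$, so that
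\[
|\phi(z)|^2\ll\sum_\theta|\phi_\theta(z)|^2=\sum_\theta w_\theta\,\phi_\theta(z)^2
\]
for some unknown numbers $w_\theta$ of modulus one.

We pass from $|\phi_\theta|^2$ to $\phi_\theta^2$ for the following reason. The quaternions that represent $\phi_\theta^2$ in Shimizu's theta lift reverse the direction $\theta$. They are therefore close to rotations by $\pi$ and have small trace. The trace variable then contributes only a fixed unary theta series, which the Cauchy--Schwarz inequality removes at no cost. What is left is the norm of a ternary theta series, and the Rallis inner product formula gives
\begin{equation}\label{eq:sketch}
|\phi(z)|^4\ll\sum_{t_\sigma=2T+O(\Delta)}L(\tfrac12,\sigma)\Bigl|\sum_\theta w_\theta\,\sigma_\theta(z)\Bigr|^2 .
\end{equation}
The Hecke eigenvalues of $\phi$ have disappeared from the right-hand side.

We insert the approximate functional equation and apply the pre-trace formula. The diagonal contributes $T^2/M$. The remaining terms have the shape $\Delta\sum_{\theta,\theta'}w_\theta\overline{w_{\theta'}}S_{\theta,\theta'}$. Here, $S_{\theta,\theta'}$ is a smooth exponential sum over the roughly $M^2$ quaternions of norm at most $T$ that move $z$ by $O(1/\Delta)$ and carry $\theta'$ to $\theta$. The trivial bound for these terms is $TM^2$. It allows $M=T^{1/3}$, which gives exactly \eqref{eq:IS}.

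The sums $S_{\theta,\theta'}$ carry no arithmetic coefficients, so it is possible to find cancellation in them. We apply Weyl differencing and then Poisson summation in all four variables, and we use the oscillation of the dual sum in $\theta$ and $\theta'$. This saves $M^{1/2}$ on average. We may then take $M=T^{2/5}$ and $\Delta=T^{1/5}$, and \eqref{eq:sketch} becomes $|\phi(z)|^4\ll T^{8/5}$.

\section{Wave Packets}\label{sec:packets}

\subsection{Notation}
Let $B$ be the quaternion algebra, $D$ its reduced discriminant, and $\cR$ the maximal order. We identify $B\otimes\RR$ with $\operatorname{Mat}_{2\times2}(\RR)$. Put $G=\mathbf{SL}_2(\RR)$ and $K=\mathbf{SO}_2(\RR)$, and write $n(x)a(y)k$ for Iwasawa coordinates. We use $\dif\mu=y^{-2}\dif x\dif y$ on $\HH$, the probability measure on $K$, and their product on $G$. A matrix $\gamma$ of negative determinant acts on $\HH$ by $z\mapsto\gamma\bar z$.

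For $n\neq0$, let $\cR_n$ be the set of elements of norm $n$, and put
\[
\mathsf T_n\sigma(z)=|n|^{-1/2}\sum_{\gamma\in\Gamma\backslash\cR_n}\sigma(\gamma z).
\]
By multiplicity one, a Hecke--Maass form is an eigenfunction of every $\mathsf T_n$ and is a multiple of a real-valued function. Sums over $\sigma$ run through an orthonormal basis of real, non-constant Hecke--Maass forms, with eigenvalues $\lambda_\sigma(n)$. By \cite{JL}, each $\sigma$ corresponds to a newform on $\Gamma_0(D)$ with spectral parameter $t_\sigma$, parity $\lambda_\sigma(-1)$, and $L$-function $L(s,\sigma)=\sum_{n\ge1}\lambda_\sigma(n)n^{-s}$. We have $L(\frac12,\sigma)\ge0$ by \cite{Gu} and $\lambda_\sigma(n)\ll|n|^{7/64+\eps}$ by \cite[Appendix 2]{Kim}.

Throughout, $T$ is large, $\eps>0$ is small and fixed, and
\[
\Delta=T^{1/5}.
\]
Implied constants may depend on $\cR$ and $\eps$. The letter $C$ in an exponent denotes an absolute constant, which may change from line to line. We write $X\lx Y$ or $X=O^*(Y)$ if $|X|\ll T^{C\eps}Y$. A number is \emph{negligible} if it is $O_j(T^{-j})$ for every $j$, and a function is negligible if all its derivatives are. Adapting the terminology of \cite{KPY}, we call a smooth function $\cI$ on a Euclidean space \emph{inert} if it is supported within distance $\lx1$ of the origin and $\partial^{\mathbf j}\cI\ll_{\mathbf j}T^{C\eps(1+|\mathbf j|)}$. The symbol $\cI$ may denote a different inert function at each occurrence.

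We write real matrices as pairs $X=(a,b)$ of complex numbers $a=a_1+ia_2$, $b=b_1+ib_2$ by
\begin{equation}\label{eq:coords}
X=\begin{pmatrix}a_1+b_1&b_2-a_2\\ b_2+a_2&a_1-b_1\end{pmatrix},\qquad\det X=|a|^2-|b|^2 .
\end{equation}
Left and right multiplication by $K$ act as the rotations $(a,b)\mapsto(e^{i\alpha}a,e^{i\beta}b)$.

\subsection{Correlations of Wave Packets}

\begin{defi}
A \emph{wave packet} of frequency $\tau\in\{T,2T\}$ is a function on $\HH$ of the form
\[
\psi(x+iy)=y^{i\tau}\,\cI(\Delta^3x,\Delta\log y).
\]
For a Hecke--Maass form $\sigma$ and $g\in G$, we put $\sigma_\psi(g)=\Delta^4\int_\HH\psi(z)\sigma(gz)\dif\mu(z)$.
\end{defi}

\begin{lem}\label{lem:corr}
Let $\psi,\psi'$ be wave packets of frequency $\tau$. For $\det X>0$, put $\mathcal C(X)=\int_\HH\psi(Xz)\overline{\psi'(z)}\dif\mu(z)$. Then
\[
\mathcal C(X)=\Delta^{-4}\Bigl(\frac{a_1+b_1}{a_1-b_1}\Bigr)^{i\tau}\,\cI\Bigl(\frac{\Delta b_1}{a_1},\frac{\Delta^2a_2}{a_1},\frac{\Delta^3b_2}{a_1}\Bigr),
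\]
up to a negligible function of $X/\sqrt{\det X}$ supported in a fixed compact subset of $G$.
\end{lem}

\begin{proof}
We may assume $\det X=1$. Let $(c,d)$ be the bottom row of $X$. If the integrand is non-zero, then $z$ and $Xz$ are $i+O^*(\Delta^{-1})$, so $b\lx\Delta^{-1}$. The oscillating factor is $|cz+d|^{-2i\tau}$. Its phase has $y$-derivative $\asymp Tc^2$ and higher $y$-derivatives $\ll Tc^2$. All $y$-derivatives of $\Re(Xz)$ are $\ll|c|$, so each $y$-derivative of the amplitude costs $\lx\Delta+\Delta^3|c|$. Integration by parts allows us to insert a smooth cutoff to $c\lx\Delta^{-2}$. Replacing $X$ by $-X$ if necessary, we then have $d=1+O^*(\Delta^{-1})$. The identity
\[
|cz+d|^2\,\Re(Xz)=2(b_1c+b_2d)+(d+2b_1)c\,(|z|^2-1)+(1+4b_2c-2c^2)x
\]
shows that $b_2\lx\Delta^{-3}$, and hence $a_2=c-b_2\lx\Delta^{-2}$.

Give $b_1$ and $\log y$ weight $1$, give $a_2$ weight $2$, and give $b_2$ and $x$ weight $3$. The Taylor expansion of $\Re(Xz)$ in these five variables contains only monomials of weight at least $3$. That of $\log\Im(Xz)$ has no constant term. Moreover,
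\[
\frac{a_1+b_1}{a_1-b_1}\,|cz+d|^2=(1+2b_2c-c^2)\Bigl(1+\frac{2cx}d+\frac{c^2|z|^2}{d^2}\Bigr)
\]
differs from $1$ by monomials of weight at least $5$, while $\tau\asymp\Delta^5$. Multiply each variable by $\Delta$ raised to its weight. The integrand is then $(\frac{a_1+b_1}{a_1-b_1})^{i\tau}$ times an inert function of the rescaled variables, and integrating over $z$ gives the claim.
\end{proof}

The value of a form at a point can be recovered from its wave packets.

\begin{lem}\label{lem:recover}
For each $\tau\in\{T,2T\}$, there is a wave packet $\psi$ of frequency $\tau$ such that
\[
|\sigma(gi)|\asymp\Delta^2\Bigl|\int_K\sigma_\psi(gk)\dif k\Bigr|
\]
for all $g\in G$ and all $\sigma$ with $|t_\sigma-\tau|\le\Delta$.
\end{lem}

\begin{proof}
Fix an even, non-zero $\psi_0\in C_c^\infty(\RR)$ with $\widehat\psi_0(\xi)=\int\psi_0(x)e^{ix\xi}\dif x\ge0$, and put $\psi=y^{i\tau}\psi_0(\Delta^3x)\psi_0(\Delta\log y)$. With $t=t_\sigma$, the mean value property gives
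\[
\int_K\sigma(gkz)\dif k=\frac{\sigma(gi)}\pi\int_{-\pi/2}^{\pi/2}\Bigl(\frac y{1+x\sin2\theta+(|z|^2-1)\sin^2\theta}\Bigr)^{1/2-it}\dif\theta .
\]
We integrate this against $\psi$. As in the previous proof, only $\theta\lx\Delta^{-2}$ contributes. Substitute $x=\Delta^{-3}x'$, $\log y=\Delta^{-1}y'$, $\theta=\Delta^{-2}\vartheta$, and put $c=2\tau/T$ and $\delta=(\tau-t)/\Delta$. The phase becomes $\delta y'+c(x'\vartheta+y'\vartheta^2)+O^*(\Delta^{-1})$. Therefore,
\[
\Delta^2\int_K\sigma_\psi(gk)\dif k=\sigma(gi)\Bigl(\frac1\pi\int_\RR\widehat\psi_0(c\vartheta)\,\widehat\psi_0(c\vartheta^2+\delta)\dif\vartheta+O^*(\Delta^{-1})\Bigr).
\]
The zeros of $\widehat\psi_0$ are isolated, so the integral is a positive continuous function of $\delta\in[-1,1]$.
\end{proof}

\section{The Theta Lift}\label{sec:theta}

In this section, $\phi$ is a real, $L^2$-normalized Hecke--Maass form with $t_\phi=T$. Fix $g\in G$ and a measurable function $w$ on $K$ with $|w|\le1$. All estimates are uniform in $g$ and $w$. For a wave packet $\psi$ of frequency $2T$, define
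\begin{equation}\label{eq:M}
\cM(\psi)=\sum_\sigma L(\tfrac12,\sigma)\Bigl|\int_Kw(k)\sigma_\psi(gk)\dif k\Bigr|^2=\Delta^8\sum_\sigma L(\tfrac12,\sigma)\,|\langle\Psi,\sigma\rangle|^2,
\end{equation}
where
\begin{equation}\label{eq:Psi}
\Psi(z)=\int_Kw(k)\psi(k^{-1}g^{-1}z)\dif k,\qquad\langle\Psi,\sigma\rangle=\int_\HH\Psi\sigma\dif\mu .
\end{equation}

\begin{prop}\label{prop:square}
For every wave packet $\psi$ of frequency $T$, there is a wave packet $\psi'$ of frequency $2T$ such that
\[
\Bigl|\int_Kw(k)\phi_\psi(gk)^2\dif k\Bigr|^2\lx1+\Delta^{-2}\cM(\psi').
\]
\end{prop}

For a coset $\Lambda$ of a lattice in a rational quadratic space and a Schwartz function $\Phi$, we write $\Theta_\Lambda(\Phi;s)=\sum_{x\in\Lambda}(\rho(s)\Phi)(x)$. Here, $\rho$ is the Weil representation of the metaplectic cover of $G$ for the character $e(x)=e^{2\pi ix}$. Norms and inner products in $s$ are taken with respect to the probability measure on a congruence quotient that depends only on $\cR$.

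\subsection{The Quaternary Theta Series}
Let $V\subset L^2(\Gamma\backslash G)$ be the representation generated by $\phi$ under right translation $R$. Let $(\phi_j)$ be an orthonormal basis of weight vectors in $V$. For $f\in C_c^\infty(G)$, put
\[
\cK_f(g)=\sum_j(R(f)\phi_j)(g)\,\overline{\phi_j(g)}.
\]
This is the restriction to the diagonal of the projection of $\frac12\sum_{\gamma\in\Gamma}f(g^{-1}\gamma g')$ onto $V\otimes\overline V$. The projection commutes with right derivatives. By the Sobolev inequality, $\cK_f$ is therefore negligible if $f$ is negligible and supported in a fixed compact set.

Let $V^*\subset L^2(\Gamma_0(D)\backslash G)$ be generated by the newform corresponding to $\phi$. A smooth vector of $V^*$ is determined by its Kirillov function $W$ on $\RR^\times$ through
\[
\varphi_W(n(x)a(y))=\sum_{n\neq0}\frac{\lambda_\phi(|n|)}{\sqrt{|n|}}W(ny)e(nx).
\]
Every $W\in C_c^\infty(\RR^\times)$ occurs, and the Rankin--Selberg method gives
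\begin{equation}\label{eq:kirillov}
\langle\varphi_{W'},\varphi_W\rangle=c_\phi\int_{\RR^\times}W'\overline W\dif^\times y,\qquad c_\phi\asymp L(1,\operatorname{Ad}\phi).
\end{equation}
We have $T^{-\eps}\ll c_\phi\ll T^\eps$, see \cite{HL}.

\begin{lem}\label{lem:shimizu}
Let $\Phi$ be smooth and compactly supported on matrices of positive determinant, and let $W\in C_c^\infty(\RR_{>0})$. Then
\[
\bigl\langle\Theta_\cR(\Phi(g^{-1}\bullet g)),\varphi_W\bigr\rangle=2c_\phi\,\cK_f(g),\qquad f(h)=\int_0^\infty\Phi(\sqrt y\,h)\overline{W(y)}\dif y .
\]
\end{lem}

\begin{proof}
The kernel $\Theta(s;g,g')=\Theta_\cR(\Phi(g^{-1}\bullet g');s)$ has level $\Gamma_0(D)$ in $s$. Let $\Theta^\phi$ be its projection onto $V\otimes\overline V$ in $(g,g')$. Shimizu's theorem says that, as functions of $s$, we have $\Theta^\phi\in V^*$ and $\Theta-\Theta^\phi\perp V^*$; see \cite{Sh} and the accounts in \cite{Wa,N2}. The coefficient of $e(x)$ in $\Theta(n(x)a(y);g,g')$ is $y\sum_{\gamma\in\Gamma}\Phi(\sqrt y\,g^{-1}\gamma g')$, and that of $e(-x)$ vanishes. So the Kirillov function of $\Theta^\phi(\bullet;g,g)$ is $2y\,\cK_{\Phi(\sqrt y\,\bullet)}(g)$ for $y>0$. Now apply \eqref{eq:kirillov}.
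\end{proof}

Splitting off the trace gives an orthogonal decomposition
\begin{equation}\label{eq:split}
\cR=\bigsqcup_{j\in\{0,1\}}(\ZZ+\tfrac j2)\oplus\Lambda_j,\qquad\Lambda_j=\{\gamma-\tfrac12\operatorname{Tr}\gamma:\gamma\in\cR,\ \operatorname{Tr}\gamma\equiv j\bmod2\}.
\end{equation}
We treat the two factors in turn.

\subsection{The Unary Theta Series}

\begin{lem}\label{lem:unary}
If $\Phi_1$ is an inert function on $\RR$, then $\|\varphi_W\cdot\Theta_{\ZZ+j/2}(\Phi_1)\|^2\lx\int|W|^2\dif^\times y$.
\end{lem}

\begin{proof}
Put $\operatorname{ht}(s)=\max_{\gamma\in\mathbf{SL}_2(\ZZ)}\Im(\gamma si)$. The transformation law of the theta series and a trivial estimate on the standard Siegel set give $|\Theta_{\ZZ+j/2}(\Phi_1;s)|^2\lx\operatorname{ht}(s)^{1/2}$. Since $D$ is square-free, the Atkin--Lehner translates of $\{n(x)a(y)k:|x|\le\frac12,\ y\ge\frac1{2D}\}$ cover $\Gamma_0(D)\backslash G$. These translations preserve $|\varphi_W|$ and change the height by a bounded factor. Let $W_k$ be the Kirillov function of $R(k)\varphi_W$. By Parseval's identity in $x$, the square of the norm in question is
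\[
\lx\int_K\int_{\RR^\times}|W_k(y)|^2\,|y|^{-1/2}\sum_{1\le n\le2D|y|}\frac{\lambda_\phi(n)^2}{\sqrt n}\dif^\times y\dif k .
\]
We have $\sum_{n\le x}\lambda_\phi(n)^2\lx x$. For $x\le T^{100}$, this is Iwaniec's bound \cite[Proposition 19.6]{DFI}, and for larger $x$, it follows from the Rankin--Selberg asymptotic. Finally, $W_k$ and $W$ have the same norm by \eqref{eq:kirillov}.
\end{proof}

\subsection{The Ternary Theta Series}
For $z=x+iy$, put
\[
\mathbf j_z=\frac1y\begin{pmatrix}-x&|z|^2\\-1&x\end{pmatrix},\qquad\text{so that}\quad g\mathbf j_zg^{-1}=\mathbf j_{gz}\quad(g\in G).
\]
The traceless matrices of positive determinant are the $r\mathbf j_z$ with $r\neq0$. For $\Phi_2\in C_c^\infty(\RR_{>0})$ and $\Psi\in C_c^\infty(\HH)$, let $\Phi_2\otimes\Psi$ be the function $r\mathbf j_z\mapsto\Phi_2(r)\Psi(z)$, extended by zero to all traceless matrices.

\begin{lem}\label{lem:ternary}
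If $\int\Psi\dif\mu=0$, then
\[
\|\Theta_{\Lambda_j}(\Phi_2\otimes\Psi)\|^2\ll\int_0^\infty|\Phi_2(r)|^2r^2\dif r\cdot\sum_\sigma L(\tfrac12,\sigma)\,|\langle\Psi,\sigma\rangle|^2 .
\]
\end{lem}

\begin{proof}
Let $\mathsf k\ge0$ be a smooth, compactly supported point-pair invariant of mass one. Its Selberg transform satisfies $|\widehat{\mathsf k}(t_\sigma)|\le1$. Put
\[
\theta(\sigma)=\int_{\Gamma\backslash\HH}\sigma(z)\,\Theta_{\Lambda_j}(\Phi_2\otimes\mathsf k(\bullet,z))\dif\mu(z).
\]
This is the theta lift of $\sigma$ from $PB^\times$ to the metaplectic group. The test function is $\prod_v\Phi_v$, where $\Phi_\infty=\Phi_2\otimes\mathsf k(\bullet,i)$ and the finite components are the characteristic functions of the closures of $\Lambda_j$.

Let $S$ consist of $\infty$ and the primes dividing $2D$. We use the Rallis inner product formula \cite{GQT}, which is made explicit for this dual pair in \cite{N1,N2}. It states that the $\theta(\sigma)$ are mutually orthogonal and that
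\[
\|\theta(\sigma)\|^2=c\,L^S(\tfrac12,\sigma)\sum_\pm\prod_{v\in S}\int_{PB_v^\times}\bigl\langle\Phi_v(h^{-1}\bullet h),\Phi_v(\pm\bullet)\bigr\rangle\,\omega_v(h)\dif h .
\]
Here, $c$ depends only on $\cR$, the Euler factors in $S$ are omitted from $L^S$, and $\omega_v$ is the matrix coefficient of the local component of $\sigma$, normalized by $\omega_v(1)=1$.

The Kim--Sarnak bound gives $L^S(\frac12,\sigma)\ll L(\frac12,\sigma)$. For $v\mid D$, the group is compact and the integral is $O(1)$. For $v=2\nmid D$, the $n$-th Cartan double coset has volume $\ll2^n$. On it, the inner product is $\ll2^{-n}$ and $\omega_v\ll2^{-n/4}$, so this integral is also $O(1)$. For $v=\infty$, the integrand vanishes on one component of $\mathbf{PGL}_2(\RR)$. The other component contributes a constant times $\pm\widehat{\mathsf k}(t_\sigma)^2\int|\Phi_2|^2r^2\dif r$. Hence
\[
\|\theta(\sigma)\|^2\ll L(\tfrac12,\sigma)\int|\Phi_2|^2r^2\dif r,
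\]
uniformly in $\sigma$ and $\mathsf k$. Since $\Psi$ has mean zero, the spectral expansion on $\Gamma\backslash\HH$ gives the pointwise identity $\Theta_{\Lambda_j}(\Phi_2\otimes(\Psi*\mathsf k))=\sum_\sigma\langle\Psi,\sigma\rangle\theta(\sigma)$. By orthogonality, the claim holds with $\Psi*\mathsf k$ on the left-hand side. Now let $\mathsf k$ run through an approximate identity and apply Fatou's lemma.
\end{proof}

\subsection{The Square of a Wave Packet}

\begin{proof}[Proof of Proposition \ref{prop:square}]
Put $f(h)=\Delta^8\int_\HH\psi(hz)\psi(z)\dif\mu(z)$. If we regard $\psi$ as a right $K$-invariant function on $G$, then $R(f)=\Delta^8R(\psi)R(\overline\psi)^*$. On $V$, both $R(\psi)$ and $R(\overline\psi)$ factor through the projection onto $\mathbb{C}\phi$. Since $\phi$ is real, it follows that
\[
\cK_f=\Delta^8\,R(\psi)\phi\cdot\overline{R(\overline\psi)\phi}=\phi_\psi^2 .
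\]
Fix $\eta\in C_c^\infty((1,2))$ of integral one, and put
\[
\Phi(X)=\Delta^{-4}\eta(\Delta^{-4}\det X)\,f(X/\sqrt{\det X}).
\]
Choose $W$ equal to $1$ on $[\Delta^4,2\Delta^4]$ with $\int|W|^2\dif^\times y\ll1$. Lemma \ref{lem:shimizu} gives
\begin{equation}\label{eq:seesaw}
2c_\phi\,\phi_\psi(h)^2=\bigl\langle\Theta_\cR(\Phi(h^{-1}\bullet h)),\varphi_W\bigr\rangle\qquad(h\in G).
\end{equation}

We now compute $\Phi$. Let $\mathsf w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. For $x\lx\Delta^{-3}$, the factor $|z|^{2iT}y^{-2iT}=(1+x^2/y^2)^{iT}$ can be absorbed in an inert function. Thus $\overline{\psi(\mathsf wz)}$ is a wave packet of frequency $T$, and $f(h)=\Delta^8\mathcal C(h\mathsf w)$ for a correlation $\mathcal C$ as in Lemma \ref{lem:corr}. For $X=t+r\mathbf j_z$, the coordinates \eqref{eq:coords} of $X\mathsf w$ are
\[
a_1=\frac{r(|z|^2+1)}{2y},\qquad b_1=\frac{r(|z|^2-1)}{2y},\qquad a_2=t,\qquad b_2=\frac{rx}y .
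\]
As $\Phi$ is even, we may restrict to $r>0$ at the cost of a factor $2$. Up to a negligible error, Lemma \ref{lem:corr} then gives
\[
\Phi(t+r\mathbf j_z)=y^{2iT}\,\cI(t,\Delta^{-2}r,\Delta^3x,\Delta\log y),\qquad r\asymp\Delta^2 .
\]
Apply Fourier inversion in the first two arguments of $\cI$. Up to a negligible error, this writes $\Phi$ as an integral, over a set of measure $\lx1$, of products $\Phi_1(t)\Phi_2(r)\psi'(z)$. Here, $\Phi_1$ is inert, $\Phi_2$ is bounded and supported on $r\asymp\Delta^2$, and $\psi'$ is a wave packet of frequency $2T$. The integral $\int\psi'\dif\mu$ is negligible, so after another negligible change we may assume that it vanishes. By Lemma \ref{lem:shimizu} and the remark on $\cK_f$ above, all these errors have a negligible effect on \eqref{eq:seesaw}.

Put $h=gk$ in \eqref{eq:seesaw} and integrate against $w(k)$. This replaces $\psi'$ by the associated function $\Psi$ of \eqref{eq:Psi}. By \eqref{eq:split}, each product contributes
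\[
\sum_{j\in\{0,1\}}\bigl\langle\Theta_{\ZZ+j/2}(\Phi_1)\,\Theta_{\Lambda_j}(\Phi_2\otimes\Psi),\varphi_W\bigr\rangle .
\]
We apply the Cauchy--Schwarz inequality, grouping the unary theta series with $\varphi_W$. By Lemmas \ref{lem:unary} and \ref{lem:ternary}, the square of this contribution is $\lx\Delta^6\cdot\Delta^{-8}\cM(\psi')$. Since $c_\phi\gg T^{-\eps}$, the proposition follows.
\end{proof}

\section{The Geometric Expansion}\label{sec:geometric}

\begin{prop}\label{prop:moment}
For every wave packet $\psi$ of frequency $2T$, we have $\cM(\psi)\lx\Delta^2$.
\end{prop}

Here, $T$ need not be a spectral parameter. We may assume that $g$ lies in a fixed compact set. Let $\mathfrak D\subset\cR$ be the two-sided ideal of elements whose norm is divisible by $D$, and let $\iota=\operatorname{diag}(-1,1)$. We deduce the proposition from the following estimate, which is proved in Section \ref{sec:sums}. For $k=(\alpha,\beta)\in\mathbb T^2=(\RR/2\pi\ZZ)^2$, we write $k(a,b)=(e^{i\alpha}a,e^{i\beta}b)$.

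\begin{prop}\label{prop:sums}
Let $\cL$ be one of the lattices $g^{-1}\cR g$ and $g^{-1}\mathfrak Dg\iota$. Let $1\ll A\lx T^{1/2}$, and let
\[
\cW(a,b)=\Bigl(\frac{a_1+b_1}{a_1-b_1}\Bigr)^{2iT}\,\cI\Bigl(\frac{a_1}A,\frac{\Delta b_1}A,\frac{\Delta^2a_2}A,\frac{\Delta^3b_2}A\Bigr)
\]
be supported on $a_1\asymp A$. Then
\[
\int_{\mathbb T^2}\Bigl|\sum_{X\in\cL}\cW(kX)\Bigr|\dif k\lx\frac{A^2}{\Delta^2}.
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:moment}]
Applying $y^2(\partial_x^2+\partial_y^2)+4T^2$ to $\psi$ a total of $j$ times gives a function of size $\ll_jT^{C\eps(j+1)}(T\Delta)^j$. The same holds for $\Psi$. By Bessel's inequality, the constant function and the forms with $|t_\sigma-2T|>T^{1/4}$ therefore contribute negligibly to $\sum|\langle\Psi,\sigma\rangle|^2$. This remains true with any weights of size $(T+|t_\sigma|)^{O(1)}$.

The number of primes dividing $D$ is even, so the root number of $L(s,\sigma)$ is
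\[
\lambda_\sigma(-1)\prod_{p\mid D}\bigl(-\sqrt p\,\lambda_\sigma(p)\bigr)=\sqrt D\,\lambda_\sigma(-D).
\]
For $|t_\sigma-2T|\le T^{1/4}$, we use the approximate functional equation \cite[Theorem 5.3]{IK} with the weight $e^{s^2}$. By Stirling's formula, the ratio of the gamma factors at $\frac12+s$ and $\frac12$ is $(T/\pi)^s+O(T^{\Re s-3/4}e^{O(|s|)})$ on any fixed line $\Re s>0$. We estimate the error term on the line $\Re s=\frac23$, where the Dirichlet series converges absolutely. This gives
\begin{equation}\label{eq:afe}
L(\tfrac12,\sigma)=\sum_{n\ge1}\frac{\lambda_\sigma(n)+\sqrt D\,\lambda_\sigma(-Dn)}{\sqrt n}\,\mathcal V\Bigl(\frac nT\Bigr)+O(1),
\end{equation}
where $\mathcal V$ is a fixed function with $x^j\mathcal V^{(j)}(x)\ll_{j,l}(1+x)^{-l}$.

Insert \eqref{eq:afe} into \eqref{eq:M} and truncate at $n\le T^{1+\eps}$. We majorize the error term by a multiple of $\lambda_\sigma(1)$, which is treated like the term $n=1$. Then we extend the spectral sum to all eigenfunctions, including the constant, and use
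\[
\sum\lambda_\sigma(n)|\langle\Psi,\sigma\rangle|^2=\frac1{2\sqrt{|n|}}\sum_{\gamma\in\cR_n}\int_\HH\Psi(\gamma z)\overline{\Psi(z)}\dif\mu(z).
\]
For $n>0$, the last integral equals
\[
\int_K\int_Kw(k)\overline{w(k')}\,\mathcal C(k^{-1}Xk')\dif k\dif k',\qquad X=g^{-1}\gamma g,
\]
where $\mathcal C$ is the correlation of $\psi$ with itself. For $n<0$, the same formula holds with $X=g^{-1}\gamma g\iota$, with $w(k'^{-1})$ in place of $w(k')$, and with $\mathcal C$ the correlation of $\psi$ with the wave packet $\psi(-\bar z)$.

Apply a smooth dyadic partition of unity to $\det X\asymp A^2$, and use $|w|\le1$ and Lemma \ref{lem:corr}. Up to a negligible error, $\cM(\psi)$ is bounded by $O(\log T)$ terms of the form
\[
\Delta^8\cdot\frac{\Delta^{-4}}{A^2}\int_{\mathbb T^2}\Bigl|\sum_{X\in\cL}\cW(kX)\Bigr|\dif k .
\]
By Proposition \ref{prop:sums}, each of them is $\lx\Delta^2$.
\end{proof}

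\section{Exponential Sums over Quaternions}\label{sec:sums}

In this section, we prove Proposition \ref{prop:sums}. We use two properties of $\cL$. First, $\cL$ and its dual $\cL^*=\{\nu:\langle\nu,\cL\rangle\subset2\pi\ZZ\}$ lie in a compact family of lattices in $\mathbb{C}^2=\RR^4$. Thus, non-zero vectors have length $\gg1$, and a rectangular box with all sides at least $1$ contains $O(\text{volume})$ lattice points. Second, the determinant is integral on $\cL$, and
\begin{equation}\label{eq:detcount}
\#\{h\in\cL:\det h=n,\ \|h\|\le S\}\ll S^{2+\eps}\qquad(S\ge1).
\end{equation}
To see this, diagonalize the norm form over $\mathbb{Q}$, fix two coordinates, and apply the divisor bound to the remaining anisotropic binary form.

We put $U=T^{C_0\eps}$ for a large absolute constant $C_0$. In this section, the exponents hidden in $\lx$ and $O^*$ do not depend on $C_0$, so that $U$ dominates the factors they stand for. We write $\lll$ for an inequality that holds up to a bounded power of $U$. It suffices to prove the proposition with $\lll$ in place of $\lx$.

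\subsection{Differencing and Poisson Summation}
Put
\[
Y=A/\Delta^2,\qquad H=Y\Delta^{1/2},\qquad\kappa=4T/A^2=4\Delta/Y^2 .
\]
If $\cW(kX)\neq0$, then $|a|\asymp A$ and $|b|\lx A/\Delta$. For given $X$, the set of such $k$ has measure $\lx\Delta^{-2}\min(1,Y/(\Delta|b|))$. Hence
\begin{equation}\label{eq:trivial}
\int_{\mathbb T^2}\sum_{X\in\cL}|\cW(kX)|\dif k\lx\frac{A^2}{\Delta^2}(1+Y^2).
\end{equation}
We may therefore assume $1\le Y\lx\Delta^{1/2}$. By a smooth dyadic partition in $d=b_1/a_1$, we may further assume that on the support of $\cW$,
\[
\text{either}\quad|d|\asymp\omega/\Delta\ \text{ with }\Delta^{-1/2}<\omega\lx1,\qquad\text{or}\quad|d|\ll\omega/\Delta\ \text{ with }\omega=\Delta^{-1/2}.
\]

Write $\Re(a,b)=(a_1,b_1)$, and fix a real, even $\chi\in C_c^\infty(\RR^2)$ of integral one. Insert
\[
1=H^{-2}\int_{\RR^2}\chi\bigl((\Re kX-x)/H\bigr)\dif x
\]
into the sum. The relevant $x$ lie in a set of area $\ll A^2\omega/\Delta$. The Cauchy--Schwarz inequality in $(x,k)$ gives
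\[
\Bigl(\int_{\mathbb T^2}\Bigl|\sum_X\cW(kX)\Bigr|\dif k\Bigr)^2\ll\omega\,\frac{A^4}{\Delta^4}\sum_{h\in\cL}\cE(h),
\]
where
\[
\cE(h)=\frac1{Y^4\Delta^2}\Bigl|\int_{\mathbb T^2}\sum_{X\in\cL}\cW(kX+kh)\overline{\cW(kX)}\,(\chi*\chi)\Bigl(\frac{\Re kh}H\Bigr)\dif k\Bigr|.
\]
Thus, it suffices to show that
\begin{equation}\label{eq:goal}
\sum_{h\in\cL}\cE(h)\lll\omega^{-1}.
\end{equation}
We have $\cE(0)\lx1$ by \eqref{eq:trivial}. For $h\ne0$, we apply Poisson summation in $X$ and translate the integration variable by $kh/2$. For $\nu\in\cL^*$, write
\[
kh=(p,q),\qquad k\nu=\kappa\,(P,Q),\qquad(a_1,b_1)=A(\xi,\zeta),
\]
with $p=p_1+ip_2$, and similarly for $q,P,Q$. The numbers
\[
u=|p|,\qquad v=|q|,\qquad s=u+v
\]
depend only on $h$. The integral over $(a_2,b_2)$ is the Fourier transform of a rescaled inert function. It gives a factor $Y^2/\Delta$ and restricts $P_2$ and $Q_2$. We obtain
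\begin{equation}\label{eq:J}
\cE(h)\ll\sum_{\nu\in\cL^*}|J(h,\nu)|,\qquad J(h,\nu)=\Delta\int\cA\,e^{i\kappa A(F+E)}\dif\xi\dif\zeta\dif\alpha\dif\beta .
\end{equation}
Here and below, we omit negligible errors; they decay rapidly in $\nu$ and can be summed. The amplitude $\cA$ is an inert function of
\begin{equation}\label{eq:amp}
\xi,\quad\frac{\Delta\zeta}\omega,\quad\frac{p_1}H,\quad\frac{q_1}H,\quad\frac{p_2}Y,\quad\frac{\Delta q_2}Y,\quad\frac{\Delta P_2}Y,\quad\frac{Q_2}Y,
\end{equation}
supported on $\xi\asymp1$. In particular, $s\lx H\lx\Delta$. The phase of $\cW$ is $4T\operatorname{artanh}(b_1/a_1)$, and its symmetric difference equals
\[
\kappa A\,(q_1\xi-p_1\zeta)\int_{-1/2}^{1/2}\frac{\dif t}{(\xi+tp_1/A)^2-(\zeta+tq_1/A)^2}.
\]
Accordingly, in \eqref{eq:J} we have
\[
F=\frac{q_1\xi-p_1\zeta}{\xi^2-\zeta^2}-P_1\xi-Q_1\zeta,\qquad E=(q_1\xi-p_1\zeta)\,E_0\Bigl(\xi,\zeta,\frac{p_1}A,\frac{q_1}A\Bigr),
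\]
where $E_0$ is a fixed smooth function that vanishes to second order in its last two arguments.

\subsection{Short Shifts}
Suppose that $0<s\le U^2Y$, and fix $k$ first. In the variables $a_1,b_1$, the derivatives of the amplitude and the derivatives of order at least two of the phase are $\lx1$. Integration by parts restricts $\nu$ by
\[
\kappa(P_1,Q_1)=-\kappa\,\xi^{-2}(q_1,p_1)+O^*(1+\kappa s/\Delta)\qquad\text{for some }\xi\asymp1 .
\]
We have $\kappa s/\Delta\lll1\lx\kappa s$. Together with \eqref{eq:amp}, this confines $k\nu$ to a box with sides $\lll\kappa s,\,1,\,1,\,\Delta/Y$.

The phase is the sum of a function of $\xi+\zeta$ and a function of $\xi-\zeta$. Their second derivatives have size $\asymp\kappa A|p_1\pm q_1|$. The Fourier transform of $\cA$ in $(\xi,\zeta)$ has $L^1$-norm $\lx1$, so we may separate the two variables and apply the second derivative test to each. This gives
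\[
\Delta\int\cA\,e^{i\kappa A(F+E)}\dif\xi\dif\zeta\lx\min\Bigl(1,\frac\Delta{\kappa A\,|p_1^2-q_1^2|^{1/2}}\Bigr).
\]
Multiplying by the number of $\nu$ and integrating over $k$, we get
\[
\cE(h)\lll\frac s{Y^2}\int_{q_2\lx Y/\Delta}\frac{\dif\alpha\dif\beta}{|p_1^2-q_1^2|^{1/2}+T^{-1}} .
\]
In the domain of integration, $\max(u,|q_1|)\asymp s$, since $s\gg1$ and $q_2\lx\Delta^{-1/2}$. For fixed $\beta$, the set of $\alpha$ with $|p_1^2-q_1^2|\le\delta s^2$ thus has measure $\ll\delta^{1/2}$, and the $\alpha$-integral is $\lx1/s$. It follows that $\cE(h)\lll Y^{-2}\min(1,Y/(\Delta v))$. The sum of this over all short shifts is $\lll1+Y^2/\Delta\lx1$.

\subsection{Stationary Phase for Long Shifts}
From now on, $s>U^2Y$. We use the following form of the method of stationary phase.

\begin{lem}\label{lem:stationary}
Let $1\le Z\le T^{O(1)}$. Let $\cA$ be a smooth function on a product of $l\le4$ lines and circles, with support of diameter $\lx1$. Let $F_1,E_1$ be real and smooth, and suppose that on this support
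\[
\partial^{\mathbf j}\cA\ll_{\mathbf j}T^{C\eps}(T^{C\eps}Z^{1/2})^{|\mathbf j|},\qquad\partial^{\mathbf j}(F_1+E_1)\lx1\quad(|\mathbf j|\ge2),\qquad\nabla E_1\lx Z^{-1/2}.
\]
Let $\mathcal S$ be the part of the support where $\nabla F_1\lx Z^{-1/2}$. Up to a negligible error, $\int\cA\,e^{iZ(F_1+E_1)}\lx\operatorname{meas}\mathcal S$.

Suppose further that $F_1$ is a rational function of bounded degree in the linear variables and in the sines and cosines of the angular ones. If its Hessian determinant has absolute value at least $\mathcal J>0$ on $\mathcal S$, then $\operatorname{meas}\mathcal S\lx Z^{-l/2}/\mathcal J$.
\end{lem}

\begin{proof}
Put $\mathbf v=\nabla(F_1+E_1)$, and insert a smooth cutoff to $|\mathbf v|\ll T^{C'\eps}Z^{-1/2}$ with $C'$ large. On the complement, integrate by parts along $\mathbf v/|\mathbf v|^2$. Each step gains a factor $\lx(Z^{1/2}|\mathbf v|)^{-1}$, which proves the first claim. By B\'ezout's theorem, $\nabla F_1$ takes each value $O(1)$ times at points where its Jacobian is non-zero. The second claim now follows from the area formula.
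\end{proof}

Put
\[
m=v+\frac u\Delta,\qquad Z=\kappa Am=\frac{4\Delta^3m}Y,\qquad\zeta=\frac ms\,\zeta' .
\]
Then $m\ge s/\Delta$ and $\Delta^2\le Z\lx\Delta^{7/2}$. We apply the lemma with $F_1=F/m$ and $E_1=E/m$ to some of the variables $\xi,\zeta',\alpha,\beta$, and we integrate trivially over the others. We call the Hessian of $F_1$ in the chosen variables the \emph{normalized Hessian}.

Let us check the hypotheses. All derivatives of $E_1$ are $\lx(H/A)^2=\Delta^{-3}$. By \eqref{eq:amp}, a $\zeta'$-derivative of $\cA$ costs $\lx\Delta^{3/2}m/s\le Z^{1/2}$. So the lemma applies to $(\xi,\zeta')$ for every $\nu$. It shows that $J(h,\nu)$ is negligible unless
\begin{equation}\label{eq:res}
P_1=\frac{2p_1d-q_1}{\xi^2}+O^*\Bigl(\frac m\Delta\Bigr),\qquad Q_1=-\frac{p_1}{\xi^2}+O^*\Bigl(\frac s\Delta\Bigr),\qquad d=\frac\zeta\xi,
\end{equation}
at some point of the support. The first condition comes from $F_\xi$ and the second from $F_\zeta$. We call such $\nu$ \emph{relevant}. They satisfy $|P|\lx m$ and $|Q|\lx s$. For relevant $\nu$, all derivatives of $F_1$ in the four variables are thus $\lx1$. An angular derivative of $\cA$ costs $\lx\Delta m/Y\le Z^{1/2}$. Hence, the lemma applies to any subset of the variables.

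Direct differentiation shows that on the support of $\cA$,
\begin{equation}\label{eq:hess}
\begin{gathered}
F_{\xi\xi}=F_{\zeta\zeta}=\frac{2q_1}{\xi^3}+O^*\Bigl(\frac s\Delta\Bigr),\qquad F_{\xi\zeta}\ll s,\qquad F_{\xi\xi}F_{\zeta\zeta}-F_{\xi\zeta}^2=\frac{4(q_1^2-p_1^2)}{(\xi^2-\zeta^2)^3},\\
F_{\xi\alpha},F_{\xi\beta}\lx\frac Y\Delta,\qquad F_{\zeta\alpha},F_{\zeta\beta}\lx Y,\qquad F_{\alpha\beta}=0,\\
F_{\alpha\alpha}=\frac{p_1\zeta}{\xi^2-\zeta^2}+P_1\xi,\qquad F_{\beta\beta}=-\frac{q_1\xi}{\xi^2-\zeta^2}+Q_1\zeta .
\end{gathered}
\end{equation}

\subsection{Long Shifts with $v\ge Uu/\Delta$}
In this case, $m\asymp v\asymp|q_1|$ and $s/\Delta\ll v/U$.

We first count the relevant $\nu$. The conditions $p_2\lx Y$ and $q_2\lx Y/\Delta$ confine $\alpha$ to $O(1)$ intervals of length $\lx Y/(u+Y)$, and $\beta$ to $O(1)$ intervals of length $\lx Y/s$. So the admissible $k$ are covered by $\lx s/(u+Y)$ squares of side $Y/s$. Suppose that \eqref{eq:res} holds at some $k$ in a square with center $k^0$. Passing from $k$ to $k^0$ changes the real parts of $p,q,P,Q$ by $O^*(Y^2/s)$ and keeps their imaginary parts $\lx Y$. Since $s/\Delta\lx Y^2/s$, we find at $k^0$ that
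\[
(P_1,Q_1)=-\xi^{-2}(q_1,p_1)+O^*(Y^2/s).
\]
Hence $k^0\nu$ lies in a box with sides $\lx\kappa s,\ \kappa Y^2/s,\ \kappa Y,\ \kappa Y$. The smallest of these numbers is $4\Delta/s\gtrapprox1$. Consequently,
\begin{equation}\label{eq:count1}
\#\{\text{relevant }\nu\}\lx\frac s{u+Y}\cdot\frac{\Delta^4}{Y^4}.
\end{equation}
Wherever the first condition in \eqref{eq:res} holds, both $F_{\alpha\alpha}$ and $F_{\beta\beta}$ equal $-q_1/\xi+O^*(s/\Delta)$. So these two derivatives and $F_{\xi\xi}$ have size $\asymp v$.

\smallskip\noindent\emph{Case I: $|\det h|\ge UY^2$.}
We use all four variables and eliminate the angular block of the Hessian. By \eqref{eq:hess}, this changes $F_{\xi\xi}$, $F_{\xi\zeta}$, $F_{\zeta\zeta}$ by $O^*(Y^2/(\Delta^2v))$, $O^*(Y^2/(\Delta v))$, $O^*(Y^2/v)$, respectively. It therefore changes the determinant of the $(\xi,\zeta)$-block by $O^*(Y^2)$. As $p_1^2-q_1^2=\det h+O^*(Y^2)$, the normalized Hessian has determinant of size $\asymp|\det h|/s^2$. Lemma \ref{lem:stationary} and \eqref{eq:count1} give
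\[
J(h,\nu)\lx\Delta\,\frac ms\,Z^{-2}\frac{s^2}{|\det h|},\qquad\cE(h)\lx\frac{s^2}{H^2(u+Y)\,v\,|\det h|}.
\]
If $|\det h|\ge s^2/4$, then $\cE(h)\lx1/(H^2(u+Y)v)$. The terms with $v\ge1$ sum to $\lx1$ by a dyadic decomposition in $u$ and $v$. For $v<1$, we use $v\ge u/\Delta$ to get $\cE(h)\lx u^{-2}$, and these terms also sum to $\lx1$. If $|\det h|<s^2/4$, then $u\asymp v\asymp s$ and $\cE(h)\lx1/(H^2|\det h|)$. By \eqref{eq:detcount}, these terms sum to $\lx1$ as well.

\smallskip\noindent\emph{Case II: $|\det h|<UY^2$.}
Here, $u\asymp v\asymp s$. We use only $\xi,\alpha,\beta$. The normalized Hessian is diagonally dominant, with determinant of size $\asymp1$. Since $\zeta\lx\Delta^{-1}$, we get $J(h,\nu)\lx Z^{-3/2}$. By \eqref{eq:detcount} and \eqref{eq:count1}, the shifts with $s\asymp S$ contribute
\[
\lll Y^2S^2\cdot\frac{\Delta^4}{Y^4}\cdot\Bigl(\frac Y{\Delta^3S}\Bigr)^{3/2}=\Bigl(\frac S{Y\Delta}\Bigr)^{1/2}\le1 .
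\]

\subsection{Long Shifts with $v<Uu/\Delta$}
In this case, $u\asymp s$ and $v\lll1$, so there are $\lll S^2$ shifts with $u\asymp S$. To finish the proof of \eqref{eq:goal}, it suffices to show that
\begin{equation}\label{eq:goal2}
\cE(h)\lll\frac1{u^2\omega}=\frac1{r^2Y^2\omega},\qquad r=\frac uY .
\end{equation}
Note that $U^2\ll r\lx\Delta^{1/2}$, $u/\Delta\le m\ll Uu/\Delta$, and $Z\ge\Delta^2r$. By \eqref{eq:amp}, we have $|p_1|\asymp u$ and
\begin{equation}\label{eq:ratio}
q_1/p_1=\pm v/u+O^*(1/(r\Delta)).
\end{equation}
A relevant $\nu$ has $|Q|\asymp u$. So the conditions $p_2,Q_2\lx Y$ confine each of $\alpha$ and $\beta$ to $O(1)$ intervals of length $\lx1/r$.

Suppose that $d$ is restricted to an interval of length $\ell$, and let us count the relevant $\nu$. The second component of $\nu$ has modulus $\kappa|Q|\asymp\Delta r/Y$, so it lies in one of $O((\Delta r/Y)^2)$ unit squares. From \eqref{eq:amp}, \eqref{eq:res}, and \eqref{eq:ratio}, we obtain
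\[
\kappa P=\pm\kappa|Q|\,(2d\pm v/u)+O(U^{O(1)}).
\]
The first component of $\nu$ is $e^{-i\alpha}\kappa P$. Here, $\kappa|P|\lll r$, and $h$ determines $\alpha$ modulo $\pi$ up to $O^*(1/r)$. Once the unit square is fixed, the first component thus lies within distance $\lll1$ of one of $O(1)$ segments of length $\ll r\Delta\ell$. Therefore,
\begin{equation}\label{eq:count2}
\#\{\text{relevant }\nu\}\lll\frac{\Delta^2r^2}{Y^2}\,(1+r\Delta\ell).
\end{equation}

Next, we examine the Hessian. By \eqref{eq:hess}, the $(\xi,\zeta')$-block of the normalized Hessian has entries $\lx1$ and determinant of size $\asymp1$. The entries that couple it to $\alpha$ and $\beta$ are $\lx1/r$. Wherever \eqref{eq:res} holds,
\[
F_{\alpha\alpha}=\frac{3p_1d-q_1}\xi+O^*\Bigl(\frac u{r\Delta}\Bigr),\qquad F_{\beta\beta}=-\frac{p_1d+q_1}\xi+O^*\Bigl(\frac u{r\Delta}\Bigr).
\]
Put
\[
\delta_\alpha=\Delta\Bigl||d|-\frac v{3u}\Bigr|,\qquad\delta_\beta=\Delta\Bigl||d|-\frac vu\Bigr| .
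\]
If $\delta_\alpha\gg U^2/r$, then the $\alpha\alpha$-entry of the normalized Hessian has size $\gg\delta_\alpha/U\gg U/r$ by \eqref{eq:ratio}, and likewise for $\beta$. Eliminating the $(\xi,\zeta')$-block changes the angular entries only by $O^*(r^{-2})$. We always use $\xi$ and $\zeta'$ in Lemma \ref{lem:stationary}, and we may add any angle with $\delta\gg U^2/r$. Up to a bounded power of $U$, the determinant of the normalized Hessian is then at least the product of the numbers $\delta$ of the added angles. An angle that is not added contributes the length $\lx1/r$ of its range. The remaining factor in \eqref{eq:J} is $\Delta m/s\lll1$.

\smallskip\noindent\emph{Case I: $\omega<U^3/r$.}
We may take $\ell\lll1/(r\Delta)$ in \eqref{eq:count2}. Adding neither angle, we get $J(h,\nu)\lll r^{-2}Z^{-1}$. Hence $\cE(h)\lll1/(rY^2)$, which implies \eqref{eq:goal2}.

\smallskip\noindent\emph{Case II: $\omega\ge U^3/r$.}
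The translation by $kh/2$ changed $d$ by $O(\Delta^{-3/2})$, so we still have $\Delta|d|\asymp\omega$. Thus $\max(\delta_\alpha,\delta_\beta)\gg\omega$. By a smooth partition of unity in $d$, we separate $O(1)$ intervals of length $\asymp U^2/(r\Delta)$ around the zeros of $\delta_\alpha$ and $\delta_\beta$. A derivative of these cutoffs costs $\lx r\le Z^{1/2}$, so Lemma \ref{lem:stationary} still applies.

On each of these intervals, we add the angle with $\delta\gg\omega$. By \eqref{eq:count2}, the contribution to $\cE(h)$ is
\[
\lll\frac{\Delta^2r^2}{Y^2}\cdot\frac{Z^{-3/2}}{r\omega}\le\frac1{r^{1/2}\Delta Y^2\omega}.
\]
On the remainder, we add both angles. There, $\delta_\alpha\delta_\beta\gg\omega/r$ and $\ell\lx\Delta^{-1}$, so the contribution is
\[
\lll\frac{\Delta^2r^3}{Y^2}\cdot\frac{rZ^{-2}}\omega\le\frac{r^2}{\Delta^2Y^2\omega}.
\]
Since $r^2\lx\Delta$, both bounds imply \eqref{eq:goal2}. This proves \eqref{eq:goal} and Proposition \ref{prop:sums}.\qed

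\section{Proof of Main Theorem}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main}}
We may assume that $\phi$ is real and $L^2$-normalized and that $T=t_\phi$ is large. Let $g\in G$, and let $\psi$ be the wave packet of frequency $T$ from Lemma \ref{lem:recover}. Choose $w$ with $|w|\le1$ and $w(k)\phi_\psi(gk)^2=|\phi_\psi(gk)|^2$. By Lemma \ref{lem:recover} and the Cauchy--Schwarz inequality,
\[
|\phi(gi)|^2\ll\Delta^4\int_K|\phi_\psi(gk)|^2\dif k=\Delta^4\int_Kw(k)\phi_\psi(gk)^2\dif k .
\]
Propositions \ref{prop:square} and \ref{prop:moment} show that the last integral is $\lx1$. Hence $|\phi(gi)|\lx\Delta^2=T^{2/5}$, uniformly in $g$. Since $\lambda=\frac14+T^2$ and $\eps$ is arbitrary, the theorem follows.\qed

\subsection{Proof of Theorem \ref{thm:mixed}}
Apply Proposition \ref{prop:moment} with $w=1$ to the wave packet of frequency $2T$ from Lemma \ref{lem:recover}. As the central values are non-negative,
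\[
\sum_{|t_\sigma-2T|\le\Delta}L(\tfrac12,\sigma)\,|\sigma(gi)|^2\ll\Delta^4\cM(\psi)\lx\Delta^6=T^{6/5}.
\]
After renaming $T$, a bounded number of such windows covers the window in the theorem.\qed

\end{document}
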